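# Near-Optimal Online Metric Matching with Polylogarithmic Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online metric matching with recourse, the servers are known in advance, clients arrive one at a time, and earlier clients may be reassigned. In general metrics, the best competitive ratio known with polylogarithmic recourse was $O(\log n)$. We give a deterministic algorithm that, in every metric space, maintains a $(1+\varepsilon)$-approximate matching at all times with $O(\varepsilon^{-7}\log^4 n)$ amortized recourse, where $n$ is the number of clients. The bound is independent of the aspect ratio and of the number of servers. A ratio of $1+\varepsilon$ with polylogarithmic recourse is new even on the line.

## 1. Introduction

A finite set $S$ of servers lies in a metric space $(X,d)$. Clients $c_1,c_2,\dots$ arrive online, at most $|S|$ in total. Several clients or servers may share a location. After the $t$-th arrival, the algorithm must assign $c_1,\dots,c_t$ to distinct servers. The cost is the sum of the client–server distances, and $\mathrm{OPT}_t$ is the minimum possible cost.

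The algorithm is *$\rho$-competitive* if its cost is at most $\rho\cdot\mathrm{OPT}_t$ for every $t$. Its *recourse* is the number of times it changes the server of a client. Its *amortized recourse* is this number divided by the number of arrivals.

### Previous results

Without recourse, the optimal deterministic ratio is $2n-1$ [KP93, KMV94]. Randomization gives $O(\log^2 n)$ [BBGN14], and there is an $\Omega(\sqrt{\log n})$ lower bound even on the line [PS23]. With recourse, the best results we know of are the following.

| Metric | Ratio | Amortized recourse | Source |
|---|---|---|---|
| general | $O(\log n)$ | $O(\log n)$ | Gupta, Krishnaswamy, Sandeep [GKS20] |
| line | $3$ | $O(\log n)$ | [GKS20] |
| line | $O(1)$ | $O(\log n)$ | Megow, Nölke [MN20] |
| line | $O(1)$ | $o(\log n)$ | announced in [Pre26] |
| line, with a server between any two clients | $1+\varepsilon$ | $O(\varepsilon^{-1.001})$ | [MN20] |
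| **general** | $\mathbf{1+\varepsilon}$ | $O(\varepsilon^{-7}\log^4 n)$ | **this paper** |

The batching method of [GKS20] can reach a constant ratio in general metrics, but it then uses $n^{\Omega(1)}$ recourse. To our knowledge, it was open whether general metrics admit a constant ratio with polylogarithmic, or even $n^{o(1)}$, recourse. We show that they do, and that the constant can be arbitrarily close to one.

**Theorem 1.** For every $\varepsilon\in(0,1/2]$ there is a deterministic online algorithm with the following guarantee. In every metric space and for every $t$, its matching after $t$ arrivals costs at most $(1+\varepsilon)\mathrm{OPT}_t$, and its total recourse so far is $O(t\,\varepsilon^{-7}\log^4(t+1))$.

The algorithm does not need to know the number of clients. Its main computation is a polynomial number of minimum-cost matchings. We do not claim that the exponents are optimal. On the line, the earlier algorithms use less recourse for their larger ratios.

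Section 6 extends the theorem to server departures. It also shows that the recourse must be amortized, both over time and over clients.

### Approach

Our algorithm resembles the dynamic Euclidean matching algorithm of Goranci, Kiss, Patel, Seybold, Szilagyi and Zheng [GKP+25]. Their matching is *implicit*: an edge specifies only regions for its endpoints, and points within a region are interchangeable. Whatever can be matched locally is matched locally. Only the *excess* is forwarded, through a shallow hierarchy of exactly solved subproblems. Each level of the hierarchy costs $O(\mathrm{OPT})$, so the approximation ratio is proportional to the depth.

Our regions are balls, whereas theirs are grid cells. We compute an optimal matching and then promise each client only some server in a ball slightly larger than its edge. New clients, and displaced clients whose balls are full, form the excess. They are forwarded to a hierarchy of depth $H=O(\log n)$, built over arrival times as in [GKS20]. When the optimal cost of the excess passes about $\varepsilon\cdot\mathrm{OPT}/H$, we recompute everything. The hierarchy therefore contributes only $O(\varepsilon\cdot\mathrm{OPT})$.

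The main new result (Proposition 6) is that only polylogarithmically many recomputations occur while $\mathrm{OPT}$ doubles. Its proof has two ingredients.

1. We optimize the slightly concave cost $d^{1-\eta}$. The beginning of an alternating path then consists essentially of a single old edge, whose client can move within its ball.
2. If there were many recomputations, alternating paths from different periods would overlap heavily. An overlap lets an earlier client borrow a server that is being kept for a later one. This shows that most periods have cheap excess, a contradiction.

That concave costs discourage chains of short moves is familiar from optimal transport [GM96].

## 2. Preliminaries

Until the end of Section 5, we assume a known upper bound $n\ge2$ on the number of clients. We aim for ratio $1+O(\varepsilon)$ and rescale $\varepsilon$ at the end. Set

$$L=\lceil\log_2 n\rceil+1,\qquad H=\lfloor\log_L n\rfloor+1,\qquad \eta=\frac{\varepsilon}{L},\qquad \delta=\frac{\varepsilon}{H}.$$

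Note that $L^H>n$, $H\le L$ and $H=O(L/\log L)$.

Let $p=1-\eta$ and $D=d^{\,p}$. Then $D$ is also a metric. **Unless stated otherwise, distances, costs and optimality refer to $D$.** A *matching* of a client set $U$ is an injection $M:U\to S$, and its cost is $D(M)=\sum_{u\in U}D(u,M(u))$.

### Alternating paths

Let $M$ match $U$ and let $M'$ match $U'\supseteq U$. The *alternating path* of $c\in U'\setminus U$ starts at $x_0=c$. As long as $M'(x_j)\in M(U)$, it continues to $x_{j+1}=M^{-1}(M'(x_j))$. Otherwise it ends at the server $\pi(c)=M'(x_j)$. Thus the path is

$$c=x_0,\ M(x_1),\ x_1,\ M(x_2),\ x_2,\ \dots,\ M(x_k),\ x_k,\ \pi(c).$$

These paths are distinct components of the graph $M\cup M'$, which has maximum degree two. Hence they are vertex-disjoint, and $\pi$ is an injection from $U'\setminus U$ into $M'(U')\setminus M(U)$. By the triangle inequality,

$$\sum_{c\in U'\setminus U}D(c,\pi(c))\le D(M)+D(M').\tag{1}$$

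The next lemma is classical [KP93, KMV94].

**Lemma 2.** Let $M$ be an optimal matching of $U$ into a server set $S'$, where $|U|<|S'|$, and let $u\notin U$. Some optimal matching of $U\cup\{u\}$ into $S'$ uses exactly the servers $M(U)$ and one more.

*Proof.* Take any optimal matching $M'$ of $U\cup\{u\}$. Let $W$ be the set of clients off the alternating path of $u$. Both $M$ and $M'$ send $W$ to servers off that path. Exchanging $M|_W$ and $M'|_W$ therefore keeps both matchings feasible, so the two restrictions have equal cost. Now use $M'$ on the path and $M$ on $W$. ∎

The following lemma is where concavity is used.

**Lemma 3 (one dominant edge).** Suppose $M$ is optimal for $U$, and let $c=x_0,\dots,x_k$ be the clients on an alternating path. Write $a(x)=D(x,M'(x))$ and $A=\sum_{j=0}^k a(x_j)$.

1. Every vertex of the path is within distance $2A$ of $c$.
2. Let $1\le j\le k$ and $\alpha=a(x_0)+\dots+a(x_{j-1})$. Then some $y\in\{x_1,\dots,x_j\}$ satisfies
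$$D(c,M(y))+D(y,x_j)\le 3\alpha/\eta.$$

*Proof.* Write $r(x)=D(x,M(x))$. Moving $x_1,\dots,x_k$ to their $M'$-servers turns $M$ into another matching of $U$. By optimality, $\sum_{l=1}^k r(x_l)\le A$. So the whole path has length at most $2A$, which proves part 1.

For part 2, let $y$ maximize $r$ among $x_1,\dots,x_j$, and put $\beta=\sum_{l=1}^j r(x_l)-r(y)$. Move $x_l$ to $M(x_{l+1})$ for $1\le l<j$, and move $x_j$ to $M(x_1)$. By optimality of $M$,

$$r(y)+\beta\le\alpha+D(x_j,M(x_1)).$$

If $u>0$ and $0\le v_l\le u$ for all $l$, concavity gives

$$\Big(u+\sum_l v_l\Big)^p\le u^p+p\,u^{p-1}\sum_l v_l\le u^p+p\sum_l v_l^p.$$

The outer inequality also holds for $u=0$. Apply it to the $d$-lengths of the $M$-edges on the subpath from $M(x_1)$ to $x_j$, with $u=d(y,M(y))$. Handle the $M'$-edges of that subpath by subadditivity of $v\mapsto v^p$. With the triangle inequality for $d$, this gives

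$$D(x_j,M(x_1))\le r(y)+(1-\eta)\beta+\alpha.$$

Combining the two bounds yields $\eta\beta\le2\alpha$. Finally, delete the edge $(M(y),y)$ from the subpath between $c$ and $x_j$. The two remaining pieces have total length $\alpha+\beta\le3\alpha/\eta$. ∎

### The buffer

The excess is handled by a structure that we call the *buffer*. It is a high-branching variant of the algorithm of [GKS20].

The buffer receives at most $n$ *requests*, which are points of $X$. Between requests, servers that it does not use may be permanently *withdrawn*. We assume that whenever a request arrives, some server is neither withdrawn nor used by the buffer. Let $R$ be the optimal cost of matching the current requests into the non-withdrawn servers.

**Lemma 4.** The buffer can maintain a matching of its requests into the non-withdrawn servers with the following properties.

1. Each request adds one server to the used set and removes none. The used set is the image of a matching of the requests of cost $R$.
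2. The maintained matching costs at most $2HR$.
3. The first $j$ requests cause at most $HLj$ assignments and reassignments.

*Proof.* By Lemma 2 we can maintain an optimal matching $Q_j$ of the first $j$ requests whose image is $\{s_1,\dots,s_j\}$, where $s_j$ is chosen when request $j$ arrives. Withdrawing unused servers preserves the optimality of $Q_j$. The costs $D(Q_j)$ are nondecreasing in $j$.

After $j$ requests, put $e_l=L^l\lfloor j/L^l\rfloor$, so that $e_0=j$ and $e_H=0$. For $0\le l<H$, block $l$ consists of the indices in $(e_{l+1},e_l]$. Match the requests of each block optimally to the servers with indices in that block. Part 1 is immediate.

By (1), applied to $Q_{e_{l+1}}$ and $Q_{e_l}$, each block costs at most $2R$. This proves part 2.

Block $l$ has fewer than $L^{l+1}$ indices and changes only when $L^l$ divides $j$. It therefore accounts for at most $Lj$ assignments during the first $j$ requests. This proves part 3. ∎

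## 3. The algorithm for a known budget

In this section and the next, we are given $B>0$ and are promised that the whole client sequence has a matching of cost at most $B$.

The algorithm works in *epochs*. At the start of an epoch, the clients present are called *old*. The first epoch has no old clients. We compute an optimal matching $M$ of the old clients, and for each old client $x$ we define:

- its *home* $M(x)$;
- its *radius* $r(x)=D(x,M(x))$;
- its *ball*, the set of servers within distance $(1+\varepsilon)r(x)$ of $x$.

Initially every old client is *local* and occupies its home. We start an empty buffer with no withdrawn servers. A server is *free* if it is neither occupied by a local client nor used by the buffer. A local client is *blocked* if its ball contains no free server.

**When a client $c$ arrives:**

1. Withdraw the home of every blocked local client that is still at home.
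2. Submit a request at the location of $c$, on behalf of $c$.
3. Let $s$ be the server that the buffer has just added to its used set.
   - **(a)** If $s$ was free, go to step 4.
   - **(b)** If $s$ was occupied by a local client $x$ that is not blocked, move $x$ to a free server in its ball. Go to step 4.
   - **(c)** If $s$ was occupied by a blocked local client $x$, *forward* $x$. That is, $x$ stops being local, and we submit a request on its behalf *at the location of its home* $M(x)$. Repeat step 3.
4. If $R>\delta B$, declare the epoch *completed* and start a new one, in which $c$ is old.

The output assigns each local client to the server it occupies. It assigns every other client to the server that the buffer gives to its request.

**Invariants.** Step 3 terminates, since each execution of 3(c) reduces the number of local clients. Afterwards the servers of local clients are disjoint from those of the buffer, so the output is a matching. The following also hold within an epoch.

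- **(I1)** Step 3(c) does not change the free set. Each arrival removes exactly one server from the free set and adds none.
- **(I2)** A withdrawn home stays occupied by its owner, because the buffer never takes it. So free servers are never withdrawn. A free server exists whenever a client arrives, so the assumption of Lemma 4 holds.
- **(I3)** The home of a forwarded client is never withdrawn, and the number of requests is at most twice the number of arrivals.

To see (I3), note that by (I1) a client forwarded in 3(c) was already blocked in step 1. Its server was not withdrawn, so it was not at home. It was therefore moved earlier by 3(b), when the buffer took its home. The buffer keeps that home for the rest of the epoch, and 3(b) runs at most once per arrival.

Distinct requests represent distinct clients, so there are at most $n$ requests.

**Lemma 5.** The output costs at most the current optimum plus $3\varepsilon B$. If $K$ epochs are completed during $t$ arrivals, the total recourse is at most $(K+2HL+1)t$.

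*Proof.* A local client $x$ pays at most $(1+\varepsilon)r(x)$. A forwarded client $x$ pays at most $r(x)$ plus the cost of its request. Whenever we produce output, $R\le\delta B$. So the total cost is at most

$$(1+\varepsilon)D(M)+2H\delta B\le D(M)+3\varepsilon B.$$

Moreover, $D(M)$ is at most the current optimum.

Each completed epoch causes at most $t$ reassignments. Step 3(b) causes at most $t$ in total. By (I3) and Lemma 4, the buffers cause at most $2HLt$. ∎

## 4. There are few epochs

**Proposition 6.** The number $K$ of completed epochs is $O(\varepsilon^{-6}\log(1/\varepsilon)\,L^4)$.

All constructions in this section, including the random choices, belong to the analysis only.

### 4.1 Setup

Let $M^*$ be an optimal matching of the whole sequence, and write $a(x)=D(x,M^*(x))$. Then $\sum_x a(x)\le B$. For each completed epoch $i\in\{1,\dots,K\}$, define:

- $M_i$ and $r_i$: its initial matching and radii;
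- $N_i$: the clients that arrive during it, including the one that completes it;
- $Y_i$: the old clients that were forwarded, or whose homes were withdrawn, during it;
- $F_i$ and $R_i$: the free set and the value of $R$ just before its last execution of step 4.

Thus $R_i>\delta B$. Put $N_{>i}=N_{i+1}\cup\dots\cup N_K$.

Let $\pi_i$ be the endpoint map of the alternating paths of $M_i$ and $M^*$. It is defined and injective on $N_i\cup N_{>i}$, and its image avoids the image of $M_i$.

For $c\in N_i$, let $P(c)$ be its alternating path for $M_i$ and $M^*$. Let $A(c)$ be the sum of $a(x)$ over the clients $x$ on $P(c)$. The paths of one epoch are disjoint, so

$$\sum_{c\in N_i}A(c)\le B.\tag{2}$$

For $z\in N_{>i}$, define

$$w_i(z)=D(z,\pi_i(z))+D(z,F_i).$$

Here $D(z,F_i)$ is the distance to the nearest server of $F_i$, and the distance to the empty set is $\infty$.

**Lemma 7.** For every completed epoch $i$:

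1. $R_i$ is at most the cost of any matching of $N_i$ into $S\setminus M_i(Y_i)$.
2. Every $y\in Y_i$ satisfies $D(y,F_i)>(1+\varepsilon)r_i(y)$.
3. $\sum_{z\in N_{>i}}w_i(z)\le7B$.

*Proof.* For part 1, all withdrawn servers lie in $M_i(Y_i)$. Extend the given matching by sending the request of each forwarded client to that client's home. This costs nothing and is allowed by (I3).

For part 2, the client $y$ was blocked at some moment of the epoch, and the free set only shrinks by (I1).

For part 3, inequality (1) gives $\sum_{z\in N_i\cup N_{>i}}D(z,\pi_i(z))\le2B$. In particular, $R_i\le2B$ by part 1.

Now consider the state just before the last step 4 of the epoch. Keep the local clients where they are, and assign the other clients according to the matching of cost $R_i$ from Lemma 4(1). This matches all clients then present, has image $S\setminus F_i$, and costs at most $(1+\varepsilon)B+R_i\le4B$. Applying (1) to this matching and $M^*$ gives $\sum_{z\in N_{>i}}D(z,F_i)\le5B$. Adding the two bounds proves part 3. ∎

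We will bound $\sum_iR_i$ by constructing cheap matchings for Lemma 7(1).

### 4.2 Pairing a client with later clients

Set

$$m=\lceil5400\,L/\varepsilon^2\rceil,\qquad J=1+\lceil\log_{1+\varepsilon/2}(m/\eta)\rceil.$$

A *scale* is one of the $L+1$ numbers $\lambda=2^lB/n$ with $l\in\{0,\dots,L\}$. The largest scale exceeds $B$.

Give each client $x$ its own half-open interval $\Omega_x$ of length $a(x)$, and let $\Omega$ be the disjoint union of these intervals. Its measure is at most $B$. The *owner* of a point $\theta\in\Omega_x$ is $x$.

Let $c\in N_i$, and let $\lambda\le A(c)$ be a scale. Concatenate the intervals of the clients $c=x_0,x_1,\dots$ of $P(c)$, in path order. Let $I(c,\lambda)\subseteq\Omega$ be the initial part of measure $\lambda$. These sets have two properties:

- For fixed $i$ and $\lambda$, the sets $I(c,\lambda)$ with $c\in N_i$ are disjoint.
- If $x_j$ owns a point of $I(c,\lambda)$, then $a(x_0)+\dots+a(x_{j-1})\le\lambda$.

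Consider a triple $(c,\lambda,\theta)$ with $\theta\in I(c,\lambda)$, and let $x$ own $\theta$. The triple is *far* if $D(c,x)>m\lambda/\eta$. Otherwise its *type* is the least integer $\tau\ge0$ with

$$D(c,x)\le(1+\varepsilon/2)^\tau\lambda.$$

There are at most $J$ types.

For each $(\lambda,\theta,\tau)$, form the *list* of all $c\in N_1\cup\dots\cup N_K$ for which $(c,\lambda,\theta)$ is a triple of type $\tau$. Order the list by arrival time. By disjointness, a list contains at most one client from each epoch.

**The trial $(c,\lambda)$.** For $c\in N_i$ and a scale $\lambda\le A(c)$, perform the following experiment.

1. Draw $\theta$ uniformly from $I(c,\lambda)$. If $(c,\lambda,\theta)$ is far, fail. Otherwise let $\tau$ be its type.
2. If fewer than $m$ clients follow $c$ in the list of $(\lambda,\theta,\tau)$, fail.
3. Draw $z$ uniformly from the next $m$ clients in that list. Note that $z\in N_{>i}$. If $w_i(z)>3\lambda/\eta$, fail. Otherwise succeed.

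Let $f(c,\lambda)$ be the probability of failure.

The trial can draw a given client $z$ only if $\lambda\le A(z)$ and $\theta\in I(z,\lambda)$. The probability that it draws $z$ is then at most $|I(c,\lambda)\cap I(z,\lambda)|/(\lambda m)$. By disjointness, for all $i$, $\lambda$ and $z$,

$$\sum_{c\in N_i}\Pr[\text{trial }(c,\lambda)\text{ draws }z]\le\frac1m.\tag{3}$$

Here and below, sums range only over trials that are defined.

**Lemma 8 (failures are rare).**

$$\Phi:=\sum_{i=1}^K\sum_{c\in N_i}\sum_\lambda\lambda f(c,\lambda)\le\frac{9K\eta B}{m}+(L+1)mJB.$$

*Proof.* We bound the contribution of each step of the trial. We use the fact that the scales smaller than a number $v\ge0$ sum to at most $2v$.

*Step 1.* By Lemma 3(1), a far triple has $\lambda<2\eta A(c)/m$. These scales sum to at most $4\eta A(c)/m$. By (2), the contribution is at most $4\eta B/m$ per epoch.

*Step 2.* Fix $\lambda$. The probability that trial $(c,\lambda)$ fails in step 2, multiplied by $\lambda$, is the measure of the points $\theta$ that cause this failure. A given $\theta$ causes it for at most $m$ clients in each of its $J$ lists, counting all epochs together. So the contribution is at most $mJB$ per scale.

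*Step 3.* Drawing $z$ causes failure only if $\lambda<\eta w_i(z)/3$. By (3) and Lemma 7(3), epoch $i$ contributes at most

$$\frac1m\sum_{z\in N_{>i}}\frac{2\eta w_i(z)}3\le\frac{5\eta B}{m}.$$

Adding the three contributions proves the lemma. ∎

**Lemma 9 (success gives a nearby server).** Let $c\in N_i$. To each successful outcome $(\theta,z)$ of trial $(c,\lambda)$ we can associate a *target* server within distance $75\lambda/(\eta\varepsilon)$ of $c$. The target is either $\pi_i(z)$, or $M_i(y)$ for an old client $y\notin Y_i$ on $P(c)$.

*Proof.* Put $\sigma=3\lambda/\eta$. Then $\lambda\le\sigma/3$ and $w_i(z)\le\sigma$. We need a target within distance $25\sigma/\varepsilon$ of $c$.

Let $x$ own $\theta$. Since $c$ and $z$ lie in the same list,

$$D(z,x)\le\lambda+(1+\varepsilon/2)D(c,x).\tag{4}$$

If $x=c$, take the target $\pi_i(z)$. By (4), its distance from $c$ is at most $\lambda+\sigma$.

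Otherwise Lemma 3(2) applies with $\alpha\le\lambda$. It gives an old client $y$ on $P(c)$ with

$$D(c,M_i(y))+D(y,x)\le\sigma.\tag{5}$$

If $y\notin Y_i$, take the target $M_i(y)$, which is within distance $\sigma$ of $c$.

Finally, suppose that $y\in Y_i$, and write $r=r_i(y)$. By (5), both $D(c,y)$ and $D(c,x)$ are at most $r+\sigma$. By (4) and (5),

$$D(y,z)\le\sigma+\lambda+(1+\varepsilon/2)(r+\sigma)\le(1+\varepsilon/2)r+3\sigma.$$

Lemma 7(2) now gives

$$(1+\varepsilon)r<D(y,F_i)\le D(y,z)+D(z,F_i)\le(1+\varepsilon/2)r+4\sigma.$$

Hence $r<8\sigma/\varepsilon$. Take the target $\pi_i(z)$. Its distance from $c$ is at most

$$D(c,y)+D(y,z)+D(z,\pi_i(z))\le(r+\sigma)+\left(\tfrac32r+3\sigma\right)+\sigma\le25\sigma/\varepsilon.\qquad∎$$

### 4.3 Proof of Proposition 6

For $c\in N_i$, let $\lambda(c)$ be the smallest scale $\lambda$ such that either $\lambda>A(c)$, or $\lambda\le A(c)$ and $f(c,\lambda)\le1/2$. It exists because the largest scale exceeds $B$.

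If $\lambda(c)$ is not the smallest scale, then trial $(c,\lambda(c)/2)$ is defined and fails with probability greater than $1/2$. So in every case,

$$\lambda(c)\le\frac Bn+4\sum_\lambda\lambda f(c,\lambda).$$

There are at most $n$ clients, so Lemma 8 gives

$$\sum_{i=1}^K\sum_{c\in N_i}\lambda(c)\le B+4\Phi\le\frac{36K\eta B}{m}+5(L+1)mJB.\tag{6}$$

Fix $i$. We assign each $c\in N_i$ fractionally to servers as follows.

- If $\lambda(c)>A(c)$, assign $c$ entirely to $\pi_i(c)$. By Lemma 3(1), this costs at most $2\lambda(c)$.
- Otherwise, distribute $c$ according to the target of trial $(c,\lambda(c))$, conditioned on success. By Lemma 9, this costs at most $75\lambda(c)/(\eta\varepsilon)$.

The servers used fall into three disjoint classes, all outside $M_i(Y_i)$. In each class, every server receives load at most one.

- A server $\pi_i(c)$ with $c\in N_i$ receives load only from $c$.
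- A server $M_i(y)$ with $y\notin Y_i$ receives load only from a client $c\in N_i$ whose path contains $y$. There is at most one such client.
- A server $\pi_i(z)$ with $z\in N_{>i}$ receives load only from trials that draw $z$. Conditioning on success at most doubles probabilities. Summing (3) over all scales bounds its load by $2(L+1)/m\le1$.

We have thus built a fractional matching of $N_i$ into $S\setminus M_i(Y_i)$. By integrality of the bipartite matching polytope, there is an integral one that costs no more. Lemma 7(1) yields

$$R_i\le\frac{75}{\eta\varepsilon}\sum_{c\in N_i}\lambda(c).$$

Sum over $i$, and use $R_i>\delta B$ together with (6):

$$K\delta B\le\frac{2700\,KB}{\varepsilon m}+\frac{375(L+1)mJB}{\eta\varepsilon}.$$

Since $\varepsilon m\ge5400H/\varepsilon=5400/\delta$, the first term on the right is at most $K\delta B/2$. Therefore

$$K\le\frac{750(L+1)mJ}{\eta\varepsilon\delta}=\frac{750\,(L+1)\,L\,H\,m\,J}{\varepsilon^3}.$$

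Substituting $H=O(L/\log L)$, $m=O(L/\varepsilon^2)$ and $J=O(\varepsilon^{-1}\log(L/\varepsilon))$ gives $K=O(\varepsilon^{-6}\log(1/\varepsilon)L^4)$. ∎

By Lemma 5 and Proposition 6, the algorithm of Section 3 has amortized recourse

$$\kappa=O(\varepsilon^{-6}\log(1/\varepsilon)L^4)$$

on every prefix of its input.

## 5. Proof of Theorem 1

### Removing the budget

We guess the budget by doubling. To avoid dependence on the aspect ratio, we permanently freeze the clients that arrived when the optimum was much smaller. Freezing is also used, in a different form, in [MN20].

Let $O_t$ be the optimal $D$-cost of $c_1,\dots,c_t$, with $O_0=0$. It is nondecreasing in $t$. Using Lemma 2, choose servers $s^*_1,s^*_2,\dots$ online so that $\{s^*_1,\dots,s^*_t\}$ is the image of an optimal matching at time $t$. By (1), for all $g<t$,

$$c_{g+1},\dots,c_t\ \text{ can be matched onto }\ s^*_{g+1},\dots,s^*_t\ \text{ at cost at most }\ O_g+O_t.\tag{7}$$

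While $O_t=0$, assign $c_t$ to $s^*_t$ and freeze it there. By (7), this costs nothing.

For $k\in\mathbb Z$, *phase $k$* is the possibly empty interval of times $t$ with $2^{k-1}<O_t\le2^k$. Let $q=\lceil\log_2(1/\varepsilon)\rceil$. When phase $k$ begins, do the following.

1. For each phase $j\le k-q$ that is not yet frozen, match its clients optimally onto the servers $s^*_t$ with $t$ in that phase. Freeze these assignments permanently.
2. Start a new copy of the algorithm of Section 3, with $B=2^{k+1}$, on the servers not used by frozen clients. Internally feed it all non-frozen clients, and then switch to its output.

The remaining arrivals of phase $k$ go to this copy.

**Cost.** Let $t$ lie in phase $k$. The frozen clients form a prefix $c_1,\dots,c_g$ and use exactly the servers $s^*_1,\dots,s^*_g$. Also, $O_g\le2^{k-q}\le\varepsilon2^k$.

By (7), the frozen clients cost at most

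$$\sum_{j\le k-q}2\cdot2^j\le4\varepsilon2^k.$$

Again by (7), the instance given to the current copy has optimum at most $O_t+\varepsilon2^k\le B$. So the promise of Section 3 holds. By Lemma 5, the complete output $\widehat M_t$ satisfies

$$D(\widehat M_t)\le4\varepsilon2^k+(O_t+\varepsilon2^k)+6\varepsilon2^k\le(1+22\varepsilon)O_t.\tag{8}$$

**Recourse.** A client of phase $j$ is fed only to the copies of phases $j,\dots,j+q-1$. So through time $t$, the copies receive at most $qt$ clients in total. They make at most $\kappa qt$ reassignments. Switching between copies adds at most $qt$, and freezing adds at most $t$. The total is

$$O(\kappa qt)=O(t\,\varepsilon^{-6}\log^2(1/\varepsilon)L^4)=O(t\,\varepsilon^{-7}L^4).$$

### Returning to the original metric

For any matching $M$ with at most $n$ edges, subadditivity and Hölder's inequality give

$$d(M)^p\le D(M)\le n^\eta\,d(M)^p.$$

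We have $n^\eta\le e^\varepsilon$, so $O_t\le e^\varepsilon\,\mathrm{OPT}_t^{\,p}$. Since $1/p\le2$, inequality (8) gives

$$d(\widehat M_t)\le\big((1+22\varepsilon)e^\varepsilon\big)^2\,\mathrm{OPT}_t=(1+O(\varepsilon))\,\mathrm{OPT}_t.$$

Dividing $\varepsilon$ by an absolute constant gives ratio $1+\varepsilon$.

### Removing the knowledge of $n$

Start with $n=2$. Whenever the number of clients exceeds $n$, double $n$, rerun the algorithm internally on all clients so far, and switch to its output. The run with $n=2^j$ causes $O(2^j\varepsilon^{-7}j^4)$ reassignments, including the switch. Summing over all $j$ with $2^j\le2t$ gives $O(t\,\varepsilon^{-7}\log^4(t+1))$. This proves Theorem 1. ∎

## 6. An extension and two limits

In this section, costs refer to the original metric $d$.

**Corollary 10.** Theorem 1 also holds when each update is a client arrival or a server departure, provided that enough servers always remain. Here $t$ counts updates.

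*Proof.* When a server $s$ departs, keep it and insert a dummy client $\hat s$ at its location. The optimum of this simulated instance is at most the true optimum. Let $M'$ be the output of Theorem 1 on the simulated instance, and let $M$ be the zero-cost matching $\hat s\mapsto s$ of the dummies.

Assign each real client $c$ to the endpoint $\pi(c)$ of its alternating path for $M$ and $M'$. These endpoints are distinct servers that have not departed. Inequality (1) holds in any metric, so the cost is at most $d(M')$.

The path of a real client changes only if $M'$ reassigns a client on it or its endpoint departs. The paths are disjoint, so each update causes at most one more reassignment than it does in the simulation. ∎

Server *arrivals* cannot be added. If client–server pairs may be inserted, any fixed ratio below $2$ requires linear recourse, already on the line [GKP+25, BSS26].

The recourse bound in Theorem 1 also cannot be made to hold per arrival or per client.

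**Proposition 11.** Consider a deterministic $\rho$-competitive algorithm, and let $t\ge1$.

1. If $\rho<3/2$, arrival $t+1$ can force $(3/2-\rho)t$ reassignments, even on the line.
2. If $\rho<3$, one client can be forced to move $t-1$ times during $t$ arrivals.

*Proof.* For part 1, put servers at $0,2,\dots,2t$ and clients at $1,3,\dots,2t-1$. One server is left unused. The next client arrives at whichever of $0$ and $2t$ is farther from that server. The optimum is $t$ both before and after this arrival.

The new client's alternating path between the two outputs ends at the unused server, so it has length at least $t$. Suppose it contains $k$ earlier clients. All of them are reassigned. Every other earlier client costs at least $1$ in each output. Hence $2\rho t\ge t+2(t-k)$, which gives $k\ge(3/2-\rho)t$.

For part 2, use the classical star with $t$ leaves at distance $1$ from the centre and one server on each leaf. The first client arrives at the centre. Each later client arrives at the leaf currently assigned to the first client.

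Inductively, the leaf clients lie at distinct leaves and the optimum is $1$. Assigning any leaf client away from its own leaf makes the total cost at least $3$. So the first client must move at every later arrival. ∎
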